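\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\kb}{{\overline k}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\bmu}{\boldsymbol{\mu}}
\newcommand{\ra}{\rightarrow}

\title[Twisted bundles and the Tate conjecture]{Twisted bundles of minimal rank, birational boundedness, and the Tate conjecture for $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Tate conjecture for $K3$ surfaces over finite fields. It is the same in every characteristic and does not use the Kuga--Satake construction. A Tate class orthogonal to all divisors yields infinitely many moduli spaces of twisted bundles, each with an ample line bundle of one fixed degree. An elementary argument going back to Matsusaka shows that they fall into finitely many isomorphism classes, and their second cohomology shows that they do not.
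\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

The starting point of this paper is the work of Charles \cite{Cha16}, who derives the Tate conjecture for $K3$ surfaces over finite fields of characteristic at least $5$ from boundedness results for moduli spaces of sheaves. He proves these results with the Kuga--Satake construction, and expresses the hope that it can be avoided. We show that it can. The resulting proof needs no assumption on the characteristic.

\begin{theorem}\label{thm:main}
Let $X$ be a $K3$ surface over a finite field $k$ of characteristic $p$, and let $\ell\neq p$ be a prime. Then the cycle class map
$$\NS(X)\otimes\Q_\ell\ra H^2(X_\kb,\Q_\ell(1))^{\mathrm{Gal}(\kb/k)}$$
is an isomorphism.
\end{theorem}

The statement is known. Elliptic $K3$ surfaces were treated by Artin and Swinnerton-Dyer \cite{ASD73}, and surfaces of finite height, for $p\geq 5$, by Nygaard and Ogus \cite{NO85}. The remaining cases are due to Maulik \cite{Mau14}, Charles \cite{Cha13} and Madapusi Pera \cite{MP15} for odd $p$, and to Kim and Madapusi Pera \cite{KM16} for $p=2$; see also \cite{IIK21}. As far as we know, every earlier proof that covers all $K3$ surfaces in a given characteristic, including that of \cite{Cha16}, passes through Kuga--Satake abelian varieties and $p$-adic Hodge theory. We replace these tools by the following finiteness statement, whose proof is elementary.

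\begin{theorem}\label{thm:finiteness}
Let $k$ be a finite field, and let $N$ and $V$ be positive integers. Up to isomorphism, there are only finitely many smooth, projective, geometrically connected varieties $M$ over $k$ of dimension $N$ with trivial canonical bundle that carry an ample line bundle $L$ such that
\begin{equation}\label{eq:lower-bound}
L^N=V\qquad\text{and}\qquad h^0(M,mL)\geq \frac{Vm^N}{N!}\quad\text{for all } m\geq 1.
\end{equation}
\end{theorem}

To apply it, suppose that $\gamma$ is a primitive Tate class on $X$ orthogonal to $\NS(X)$. For each large power $r$ of $\ell$, the reduction of $\gamma$ modulo $r$ defines a Brauer class of order $r$. We consider a moduli space $M$ of twisted sheaves of rank $r$ whose dimension does not depend on $r$. Donaldson's map $\mu$ sends a polarization of $X$ to a divisor class on $M$, and the main point is that this class is \emph{ample}, of degree independent of $r$. The inequality in (\ref{eq:lower-bound}) then follows from Kodaira vanishing on a lift to characteristic zero. So infinitely many of these spaces are isomorphic, whereas the cohomology of $M$ bounds $r$.

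\bigskip

Several of these ideas are borrowed. Turning a failure of the Tate conjecture into infinitely many varieties over one finite field is the method of \cite{Tat66a, ASD73}. The use of sheaves twisted by $\gamma/\ell^n$, and of the growth of discriminants, is due to Lieblich, Maulik and Snowden \cite{LMS14}. It is Charles's idea to look for line bundles of low degree on higher-dimensional moduli spaces and to prove birational boundedness for them. Our line bundle is the analogue of the one he uses on two-dimensional moduli spaces when the Picard number is at least $2$. The main step toward Theorem \ref{thm:finiteness} is essentially the part of Matsusaka's big theorem that holds in any characteristic \cite{Mat72, LM75}; we give a short proof using Frobenius. What we add is a choice of moduli space for which this classical argument applies.

No result of \cite{Cha16} or \cite{LMS14} is used, and there is no case division according to the height or the Picard number of $X$. Besides the two results recalled below, we rely on the existence of moduli spaces of twisted sheaves and on the description of these spaces over $\C$.

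\bigskip

Section 2 constructs the moduli spaces and their polarizations. Section 3, which can be read on its own, proves Theorem \ref{thm:finiteness}. Section 4 proves Theorem \ref{thm:main}.

\subsection{Two preliminary results}

\begin{proposition}[Deligne]\label{prop:lifting}
Let $(X,H)$ be a polarized $K3$ surface over a finite field $k$. After a finite extension of $k$, the pair $(X,H)$ lifts to a smooth projective scheme $\mathcal X$ over a discrete valuation ring $R$ that is finite and flat over $W(k)$ and has residue field $k$.
\end{proposition}

\begin{proof}
By \cite[1.6--1.8]{Del81}, there is a lift over a finite extension of $W(\kb)$. It is defined over a finitely generated, flat $W(k)$-subalgebra, and $(X_\kb,H)$ is the fiber at a closed point. Restrict to a quasi-section through that point.
\end{proof}

\begin{proposition}[{Tate \cite[Theorem 5.2]{Tat66b}}]\label{prop:independence}
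If the Tate conjecture for divisors on a smooth projective surface over a finite field of characteristic $p$ holds for one prime $\ell\neq p$, then it holds for all of them.
\end{proposition}

\section{Twisted bundles of minimal rank on $K3$ surfaces}

\subsection{Statement of the result}

We work throughout this section in the following situation.

\smallskip

\noindent\textbf{Setup.} Let $(X,H)$ be a polarized $K3$ surface of degree $2d$ over a finite field $k$ of characteristic $p$. Assume that $\NS(X)=\NS(X_\kb)$, and that $(X,H)$ has a lift $\mathcal X$ over $R$ as in Proposition \ref{prop:lifting}. Let $\ell$ be a prime that does not divide $2p\,\mathrm{disc}(\NS(X))$. The unimodular lattice $\Lambda=H^2(X_\kb,\Z_\ell(1))$ is then an orthogonal direct sum
$$\Lambda=(\NS(X)\otimes\Z_\ell)\oplus T.$$
Let $\gamma\in T$ be a primitive, Galois-invariant class with $\gamma^2=2g$, where $g$ is a nonnegative integer. Let $r>g+1$ be a power of $\ell$, and put
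$$\Lambda_r=\{x\in\Lambda \mid x.\gamma\in r\Z_\ell\}.$$

\begin{theorem}\label{thm:moduli}
There exist a smooth, projective, geometrically connected variety $M$ over $k$ of dimension $N=2g+2$ with trivial canonical bundle, and an injective map
$$\mu:\Lambda\otimes\Q\ra H^2(M_\kb,\Q_\ell(1))$$
induced by an algebraic cycle on $X\times M$ with rational coefficients, such that the group $\Lambda_M=H^2(M_\kb,\Z_\ell(1))$ is torsion-free and the following hold.
\begin{enumerate}[(i)]
\item There is an ample line bundle $L$ on $M$ satisfying (\ref{eq:lower-bound}) with $V=N!\,d^{g+1}/(g+1)!$.
\item If $g>0$, then $\Lambda_M=\Z_\ell u\oplus\mu(\Lambda_r)$ for an element $u$ such that $r^2u+\mu(r\gamma)$ is the class of a divisor on $M_\kb$.
\item If $g=0$, then $\Lambda_M=\mu(\Lambda_r+\Z_\ell\,\gamma/r)$.
\end{enumerate}
\end{theorem}

The proof takes up the rest of the section. Let $K$ be the fraction field of $R$, and fix an embedding $\overline K\subset\C$. For any smooth projective $R$-scheme, we identify the $\ell$-adic cohomology of the geometric special fiber with that of the complex fiber. In particular $\Lambda=H^2(\mathcal X_\C,\Z)\otimes\Z_\ell$.

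\subsection{The moduli space}

Since $H^1(X_\kb,\bmu_r)=0$ and $k$ is finite, the class of $\gamma$ modulo $r$ comes from $H^2(X,\bmu_r)$. By proper base change, this group is $H^2(\mathcal X,\bmu_r)$. Choose a $\bmu_r$-gerbe over $\mathcal X$ with this class. A \emph{twisted sheaf} is a coherent sheaf of weight $1$ on this gerbe, or on a base change of it \cite{Lie07}.

A twisted sheaf $E$ on a geometric fiber of $\mathcal X$ has rational Chern classes, and hence a Mukai vector $v(E)=\ch(E)\sqrt{\td}$. Riemann--Roch gives $\chi(E,E)=-v(E)^2$ for the Mukai pairing
$$\langle(a,x,c),(a',x',c')\rangle=x.x'-ac'-a'c.$$
If $E$ has rank $r$, then $\det E$ is an untwisted line bundle. We consider the twisted sheaves such that
\begin{equation}\label{eq:conditions}
E\text{ is torsion-free of rank } r,\qquad \det E\simeq\mathcal O,\qquad \chi(E,E)=-2g.
\end{equation}
Equivalently, $E$ is torsion-free with Mukai vector
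$$v=(r,0,-g/r).$$

\begin{lemma}\label{lem:minimal}
On a geometric fiber of $\mathcal X$, the rank of every twisted sheaf is divisible by $r$. A twisted sheaf satisfying (\ref{eq:conditions}) is stable, simple and locally free.
\end{lemma}

\begin{proof}
The determinant of a twisted sheaf of rank $\rho$ trivializes $\rho$ times the Brauer class of the gerbe. Line bundles on the fiber specialize to $\NS(X)$, so the Kummer sequence gives $\rho\gamma\in\NS(X)+r\Lambda$. Projecting to $T$, where $\gamma$ is primitive, we see that $r$ divides $\rho$.

Consequently a torsion-free twisted sheaf of rank $r$ has no nonzero subsheaf of smaller rank. It is therefore stable and simple. This applies to $E$ and to its double dual $E'$. If $n$ is the length of $E'/E$, Riemann--Roch and Serre duality give
$$-2g+2rn=\chi(E',E')\leq 2.$$
As $r>g+1$, this forces $n=0$.
\end{proof}

By Gabber's theorem \cite[Theorem 4.2.1]{CTS21}, there is a locally free twisted sheaf $G$ of positive rank over $\mathcal X$. The functor $E\mapsto G^\vee\otimes E$ identifies twisted sheaves with coherent modules over the Azumaya algebra $\End(G)$. The modules coming from (\ref{eq:conditions}) all have the same Hilbert polynomial $P$.

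By the theorem of Simpson and Langer \cite[Theorem 4.7]{Sim94}, \cite[Theorem 1.1]{Lan14}, stable modules with Hilbert polynomial $P$ have a quasi-projective moduli scheme over $R$, compatible with base change. Triviality of $\det E$ is an open and closed condition, because $\Pic_{\mathcal X/R}$ is separated and unramified. We obtain a moduli scheme $\mathcal M$ over $R$ for the sheaves (\ref{eq:conditions}). Let $M$ be its special fiber.

\begin{lemma}\label{lem:smooth}
The scheme $\mathcal M$ is smooth and projective over $R$.
\end{lemma}

\begin{proof}
This is Mukai's argument. Since $E$ is simple, Serre duality shows that the trace $H^2(\End(E))\ra H^2(\mathcal O)$ is an isomorphism. It sends an obstruction to deforming $E$ to the obstruction to deforming $\det E\simeq\mathcal O$, which vanishes. So $\mathcal M$ is smooth.

For properness, let $R'$ be a discrete valuation ring over $R$, and let $E$ satisfy (\ref{eq:conditions}) on the generic fiber of $\mathcal X_{R'}$. Extend $E$ to a reflexive twisted sheaf on the regular scheme $\mathcal X_{R'}$. The extension is flat over $R'$ and its closed fiber is torsion-free. That fiber thus satisfies (\ref{eq:conditions}), and is stable by Lemma \ref{lem:minimal}.
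\end{proof}

Pairs consisting of a sheaf $E$ and a trivialization of $\det E$ form a $\bmu_r$-gerbe over $\mathcal M$, over which there is a universal twisted bundle $\mathcal E$ with trivial determinant. We regard its Chern classes as rational classes on $\mathcal X\times_R\mathcal M$. The bundle $\End(\mathcal E)$ descends to that scheme, and $c_2(\mathcal E)=c_2(\End(\mathcal E))/2r$. Writing $\pi_X$ and $\pi_M$ for the projections, we define Donaldson's map on each geometric fiber by
$$\mu(x)=\pi_{M*}\big(c_2(\mathcal E)\cup\pi_X^*x\big).$$
It is Galois-equivariant and compatible with specialization.

\subsection{The cohomology of the moduli space}

Choose $\xi\in H^2(\mathcal X_\C,\Z)$ congruent to $\gamma$ modulo $r$, and consider the lattice
$$\Gamma=\exp(-\xi/r)\,H^*(\mathcal X_\C,\Z)\subset H^*(\mathcal X_\C,\Q),$$
with the pairing and the weight $2$ Hodge structure induced by the usual Mukai ones. It contains the Mukai vectors of twisted sheaves. (This fixes the sign convention for the class of a gerbe.) We use the following result.

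\begin{theorem}[{Yoshioka \cite[Theorems 3.16 and 3.19]{Yos06}}]\label{thm:Yoshioka}
Let $w\in\Gamma$ be a primitive class of type $(1,1)$ and positive rank with $w^2\geq0$, and let $H$ be general with respect to $w$. The moduli space $M(w)$ of stable twisted sheaves on $\mathcal X_\C$ with Mukai vector $w$ is an irreducible holomorphic symplectic variety, deformation-equivalent to the Hilbert scheme of $w^2/2+1$ points on a $K3$ surface. The Mukai homomorphism
$$\theta:w^\perp\cap\Gamma\ra H^2(M(w),\Z)$$
is a surjective morphism of Hodge structures that carries the Mukai pairing to the Beauville--Bogomolov form $q$. Its kernel is $0$ if $w^2>0$, and $\Z w$ if $w^2=0$.
\end{theorem}

Yoshioka's Mukai vectors are ours multiplied by $\exp(-c_1(G)/\rk(G))$, which does not affect the statement. The genericity of $H$ is a condition on subsheaves of smaller rank, so it is empty for $w=v$ by Lemma \ref{lem:minimal}. Furthermore,
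$$\exp(\xi/r)\,v=\Big(r,\ \xi,\ \frac{\xi^2-2g}{2r}\Big)$$
is integral, because $\xi^2$ is even, $r$ is odd and $\xi^2\equiv 2g$ modulo $r$. It is primitive because $\ell$ does not divide $\xi$. So the theorem applies to $M(v)=\mathcal M_\C$.

It follows that $M$ is geometrically connected of dimension $2g+2$ and that $\Lambda_M$ is torsion-free. The relative canonical bundle of $\mathcal M$ is trivial on the generic fiber. As $M$ is an integral principal divisor in $\mathcal M$, that bundle is trivial on $\mathcal M$, and hence on $M$.

Up to a global sign, $\theta(y)$ is the degree $2$ part of $\pi_{M*}(\ch(\mathcal E)\,\pi_X^*(\sqrt{\td}\,y^\vee))$, where $(a,x,c)^\vee=(a,-x,c)$. Since $\ch_2(\mathcal E)=-c_2(\mathcal E)$, we get
$$\theta(0,x,0)=\mu(x).$$
In particular, $\mu$ is injective.

\begin{proof}[Proof of Theorem \ref{thm:moduli}, (ii) and (iii)]
Since $(\xi-\gamma)/r$ lies in $\Lambda$, we have
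$$\Gamma\otimes\Z_\ell=\exp(-\gamma/r)\,(\Z_\ell\oplus\Lambda\oplus\Z_\ell).$$
Put $e=\exp(-\gamma/r)=(1,-\gamma/r,g/r^2)$. The elements of $\Gamma\otimes\Z_\ell$ are the classes
$$ae+(0,\,x,\,c-x.\gamma/r),\qquad a,c\in\Z_\ell,\quad x\in\Lambda.$$
As $\langle e,v\rangle=0$, such a class is orthogonal to $v$ exactly when $x.\gamma=rc$. Therefore
$$(v^\perp\cap\Gamma)\otimes\Z_\ell=\Z_\ell e\oplus(0,\Lambda_r,0).$$
Let $u=\theta(e)$.

If $g=0$, then $v=re+(0,\gamma,0)$ lies in the kernel of $\theta$. So $u=-\mu(\gamma/r)$, which gives (iii).

If $g>0$, then $\theta$ is bijective, and $\Lambda_M=\Z_\ell u\oplus\mu(\Lambda_r)$. The class
$$\delta=r^2e+(0,r\gamma,0)=(r^2,0,g)$$
is of type $(1,1)$ and orthogonal to $v$. It lies in $\Gamma$, since $\exp(\xi/r)\,\delta=(r^2,r\xi,g+\xi^2/2)$. By the Lefschetz $(1,1)$ theorem, $\theta(\delta)=r^2u+\mu(r\gamma)$ is the class of a divisor on $\mathcal M_\C$. Specializing this divisor gives (ii).
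\end{proof}

\subsection{An ample line bundle of low degree}

Over $\C$, the positivity of $\mu(H)$ is familiar from the work of Le Potier and Li on the Donaldson--Uhlenbeck compactification, see \cite[Chapter 8]{HL10}. On the special fiber we argue directly, by averaging two polarizations that come from geometric invariant theory.

\begin{lemma}\label{lem:ample}
The class $\mu(H)$ is the class of an ample $\Q$-divisor on $M_\kb$.
\end{lemma}

\begin{proof}
Let $\lambda(m)=c_1(R\pi_{M*}(G^\vee\otimes\mathcal E(mH)))$, viewed as a rational divisor class on $M_\kb$. Since $c_1(\mathcal E)=0$, the Grothendieck--Riemann--Roch theorem gives
$$\lambda(m)=\lambda_0-m\,\rk(G)\,\mu(H),\qquad\lambda_0=\rk(G)\,\pi_{M*}\ch_3(\mathcal E)+\mu(c_1(G)).$$

Fix $n\gg m\gg0$. The moduli space is the quotient by $\mathrm{SL}_{P(m)}$ of the scheme that parametrizes sheaves $E$ together with a basis of $H^0(G^\vee\otimes E(mH))$. All points of this scheme are stable for the ample line bundle with fibers $\det H^0(G^\vee\otimes E(nH))$. Over algebraically closed fields of any characteristic, this is \cite[Proposition 2.2, Theorems 2.3 and 2.4]{HS05}, which treats exactly the case of modules of minimal rank. The induced ample class on the quotient is a positive multiple of
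$$P(m)\lambda(n)-P(n)\lambda(m)=\rk(G)\big(mP(n)-nP(m)\big)\,\mu(H)-\big(P(n)-P(m)\big)\,\lambda_0.$$
Since $P$ is quadratic with positive leading coefficient, both expressions in parentheses are positive. Hence $\mu(H)-\varepsilon\lambda_0$ is ample for some rational $\varepsilon>0$.

All our sheaves are locally free, so $E\mapsto E^\vee$ identifies $M$ with the corresponding moduli space for the inverse gerbe. Repeat the argument there, with $G^\vee$ and $\mathcal E^\vee$ in place of $G$ and $\mathcal E$. This leaves $\mu$ unchanged and replaces $\lambda_0$ by $-\lambda_0$. Hence $\mu(H)+\varepsilon'\lambda_0$ is ample for some rational $\varepsilon'>0$. The class $\mu(H)$ is a convex combination of these two ample classes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:moduli}, (i)]
Since $\xi.H\equiv\gamma.H=0$ modulo $r$, the class $(0,H,0)$ lies in $v^\perp\cap\Gamma$. So $\mu(H)$ is an integral class of type $(1,1)$ on $\mathcal M_\C$, with $q(\mu(H))=2d$. It is the class of a unique line bundle $\mathcal L$ on $\mathcal M_{\overline K}$. By uniqueness, the isomorphism class of $\mathcal L$ is Galois-invariant, and so is that of its specialization to $M_\kb$. As $\mathrm{Br}(k)=0$, this specialization descends to a line bundle $L$ on $M$. By Lemma \ref{lem:ample}, $L$ is ample, and therefore so is $\mathcal L$.

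On a deformation of the Hilbert scheme of $n$ points on a complex $K3$ surface, a line bundle $A$ has Euler characteristic $\binom{q(A)/2+n+1}{n}$ by \cite[\S5]{EGL01}; see \cite[Example 23.19]{GHJ03}. Semicontinuity and Kodaira vanishing on $\mathcal M_\C$ now give, for every $m\geq1$,
$$h^0(M,mL)\geq h^0(\mathcal M_\C,m\mathcal L)=\binom{dm^2+g+2}{g+1}\geq\frac{d^{g+1}m^N}{(g+1)!}.$$
The right-hand side is the leading term of $\chi(m\mathcal L)=\chi(mL)$, so it equals $L^Nm^N/N!$.
\end{proof}

\section{Finiteness results for polarized varieties}

\subsection{Birational boundedness in positive characteristic}

In this subsection, $M$ is an integral projective variety of dimension $N\geq 1$ over an algebraically closed field $\kappa$ of characteristic $p>0$, and $L$ is an ample line bundle on $M$ with $L^N=V$.

\begin{lemma}\label{lem:degree}
Let $\phi:M\dashrightarrow\mathbb P^b$ be given by sections of $mL$. Let $Z\subset M\times\mathbb P^b$ be the closure of its graph, and let $A$ be the pull-back of $\mathcal O(1)$ to $Z$. Then
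$$A^j.L^{N-j}\leq m^jV\qquad\text{for }0\leq j\leq N.$$
If the image $Y$ of $Z$ in $\mathbb P^b$ has dimension $j$, then $\deg Y\leq m^jV$. If $j=N$, then $\deg\phi\cdot\deg Y\leq m^NV$.
\end{lemma}

\begin{proof}
On $Z$, the line bundle $mL-A$ has a nonzero section, and $A$ and $L$ are nef. So $A^j.L^{N-j}\leq m\,A^{j-1}.L^{N-j+1}$, and the first claim follows by induction. If $\dim Y=j$, then $A^j.L^{N-j}$ is the product of $\deg Y$ and of the $L$-degree of the generic fiber of $Z\ra Y$. The latter is a positive integer, equal to $\deg\phi$ when $j=N$.
\end{proof}

\begin{proposition}\label{prop:birational}
There is an integer $m$, depending only on $N$ and $V$, such that if $(M,L)$ satisfies (\ref{eq:lower-bound}), then $|mL|$ maps $M$ birationally onto its image.
\end{proposition}

\begin{proof}
By (\ref{eq:lower-bound}), $L$ has a nonzero section $s$. Let $W_m=s^{-m}H^0(M,mL)\subset\kappa(M)$. These spaces contain $1$, and $W_aW_b\subset W_{a+b}$. Let $Y_m$ be the closure of the image of $M$ under $|mL|$. Its function field $K_m$ is the subfield of $\kappa(M)$ generated by $W_m$.

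We first show that $\dim Y_m=N$ for $m\geq m_0=(N+1)!+1$. If $j=\dim Y_m<N$, the classical bound for the degree of a nondegenerate variety and Lemma \ref{lem:degree} give
\begin{equation}\label{eq:upper-bound}
h^0(M,mL)\leq\deg Y_m+j\leq m^jV+j.
\end{equation}
Thus $Vm^N/N!\leq m^{N-1}V+N$, which is false for $m\geq m_0$. For these $m$, the degree $e_m=[\kappa(M):K_m]$ is finite, and
\begin{equation}\label{eq:degree}
e_m\deg Y_m\leq m^NV.
\end{equation}

Let $t=2N^2$ and $m\geq m_0$. We claim that if $K_{tm}=K_m$, then $e_m=1$.

Choose $x_1,\dots,x_N\in W_m$ whose differentials form a basis of $\Omega_{K_m/\kappa}$. They form a $p$-basis of $K_m$. So if $Q$ is a power of $p$, the $Q^N$ monomials $x^a$ with $0\leq a_i<Q$ are linearly independent over the subfield $K_m^Q$ of $Q$-th powers. Let $w_1,\dots,w_h$ be a basis of $W_{tm}$. By assumption the $w_i^Q$ lie in $K_m^Q$, and they are linearly independent over the perfect field $\kappa$. Hence the $hQ^N$ functions
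$$w_i^Q\,x^a$$
are linearly independent over $\kappa$.

Each $x^a$ is a product of at most $NQ$ elements of $W_m$, and thus of $\lceil NQ/t\rceil$ elements of $W_{tm}$. So $hQ^N$ is at most the value of the Hilbert function of $Y_{tm}$ at $Q+\lceil Q/2N\rceil$. Divide by $Q^N$ and let $Q$ tend to infinity. Using (\ref{eq:lower-bound}) on the left, and (\ref{eq:degree}) with $e_{tm}=e_m$ on the right, we obtain
$$\frac{V(tm)^N}{N!}\leq h\leq\Big(1+\frac1{2N}\Big)^N\frac{\deg Y_{tm}}{N!}<\frac{2}{e_m}\cdot\frac{V(tm)^N}{N!}.$$
So $e_m<2$, which proves the claim.

The sequence $e_{m_0},e_{tm_0},e_{t^2m_0},\dots$ therefore decreases strictly until it reaches $1$. Its first term is at most $m_0^NV$ by (\ref{eq:degree}). We can take $m=t^{m_0^NV}m_0$.
\end{proof}

\subsection{Varieties with trivial canonical bundle over finite fields}

We use two standard facts.

First, over a finite field, a given projective space contains only finitely many subvarieties of bounded degree. Indeed, a subvariety of degree at most $n$ is the zero set of a space of forms of degree $n$.

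Second, a birational map $f:M\dashrightarrow M_0$ between smooth projective varieties with trivial canonical bundles is an isomorphism in codimension $1$. Indeed, $f$ is defined on an open set $U$ whose complement has codimension at least $2$. A generator of $\omega_{M_0}$ pulls back to a nonzero form on $U$, which extends to $M$ and hence vanishes nowhere. So $f|_U$ is \'etale and birational, that is, an open immersion. The same holds for $f^{-1}$.

\begin{proof}[Proof of Theorem \ref{thm:finiteness}]
Let $m$ be as in Proposition \ref{prop:birational}. For each pair $(M,L)$ as in the theorem, a basis of $H^0(M,mL)$ defines a birational map from $M$ to a subvariety $Y$ of a projective space over $k$. By Lemma \ref{lem:degree}, and by (\ref{eq:upper-bound}) with $j=N$, the degree of $Y$ and the dimension of the projective space are bounded. So only finitely many $Y$ occur, and we may restrict to the pairs that give one of them.

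Fix such a pair $(M_0,L_0)$ and an embedding $M_0\subset\mathbb P^b$. The birational map $Y\dashrightarrow M_0$ is given by forms of some degree $c$. For any other pair $(M,L)$ giving $Y$, we obtain a birational map $f:M\dashrightarrow M_0\subset\mathbb P^b$ defined by sections of $cmL$. It is an isomorphism in codimension $1$.

Choose $D\in|L|$ defined over $k$, and let $D_0=f_*D$. This divisor is obtained by pulling $D$ back to the closure of the graph of $f$ and pushing forward to $M_0$. By Lemma \ref{lem:degree},
$$\deg D_0=A^{N-1}.L\leq(cm)^{N-1}V.$$
So there are finitely many possibilities for the effective divisor $D_0$. Finally, $D_0$ determines $M$, because $L$ is ample:
$$M\simeq\mathrm{Proj}\bigoplus_{j\geq0}H^0(M,jD)\simeq\mathrm{Proj}\bigoplus_{j\geq0}H^0(M_0,jD_0).$$
\end{proof}

\section{The Tate conjecture for $K3$ surfaces over finite fields}

It remains to see that the varieties of Theorem \ref{thm:moduli} cannot all lie in a finite set. When $\gamma^2\neq0$, this is a form of the discriminant argument of \cite{LMS14, Cha16}. We also allow $\gamma^2=0$, so as not to assume that Frobenius is semisimple.

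\begin{proof}[Proof of Theorem \ref{thm:main}]
The cycle class map is injective, and it suffices to prove surjectivity after a finite extension of $k$. Choose a polarization $H$ of degree $2d$. We may assume that $\NS(X)=\NS(X_\kb)$ and that $(X,H)$ lifts as in Proposition \ref{prop:lifting}. By Proposition \ref{prop:independence}, we may also assume that $\ell$ does not divide $2p\,\mathrm{disc}(\NS(X))$. With the notation of Section 2, and writing $F$ for Frobenius, we have
$$\Lambda^F=(\NS(X)\otimes\Z_\ell)\oplus T^F.$$
Assume by contradiction that $T^F\neq0$.

If the intersection form on $T^F$ is not zero, choose a primitive $\gamma\in T^F$ with $\gamma^2\neq0$. The squares form an open subgroup of $\Z_\ell^\times$, so after multiplying $\gamma$ by a unit we have $\gamma^2=2g$ for a positive integer $g$. If the form is zero, choose any primitive $\gamma\in T^F$. Then $g=0$, and $\gamma$ is orthogonal to all of $\Lambda^F$.

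For every power $r>g+1$ of $\ell$, Theorem \ref{thm:moduli} provides a variety over $k$ that satisfies the hypotheses of Theorem \ref{thm:finiteness}, with $N$ and $V$ independent of $r$. So a single variety $M$ occurs for infinitely many $r$. We reach a contradiction by finding a positive integer $c$, depending only on $M$, that is divisible by each such $r$.

\medskip

\noindent\emph{The case $g>0$.} The group of divisors on $M_\kb$ modulo numerical equivalence is finitely generated. Taking degrees on finitely many suitable curves embeds it in some $\Z^s$. Let $c$ be the order of the torsion subgroup of the cokernel. If the degree of a divisor $D$ on every curve is divisible by an integer $n$, then $cD$ is numerically equivalent to $n$ times a divisor. Since $\Lambda_M$ is torsion-free, the class of $cD$ then lies in $n\Lambda_M$.

Let $D$ be a divisor of class $r^2u+\mu(r\gamma)$, and let $C$ be a curve in $M_\kb$. Since $\mu$ is induced by an algebraic cycle, the degree of $\mu(\gamma)$ on $C$ is the intersection number of $\gamma$ with an element of $\NS(X)\otimes\Q$. This is zero. So $D.C=r^2(u.C)$ is divisible by $r^2$, and therefore
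$$c\,\big(r^2u+\mu(r\gamma)\big)\in r^2\Lambda_M=r^2\Z_\ell u\oplus\mu(r^2\Lambda_r).$$
It follows that $cr\gamma\in r^2\Lambda$. As $\gamma$ is primitive, $r$ divides $c$.

\medskip

\noindent\emph{The case $g=0$.} Let $c$ be the order of the torsion subgroup of $\Lambda_M/(F-1)\Lambda_M$. The Galois-equivariant map $\mu$ identifies $\Lambda_M$ with $\Lambda'=\Lambda_r+\Z_\ell\,\gamma/r$. Note that $\Lambda'.\gamma\subset r\Z_\ell$, since $\gamma^2=0$.

As $\Lambda$ is unimodular, there is $\eta\in\Lambda$ with $\eta.\gamma=1$. The class $y=F\eta-\eta$ is orthogonal to $\gamma$, so it lies in $\Lambda'$. Moreover $ry=(F-1)(r\eta)$ with $r\eta\in\Lambda'$. Thus $y$ is torsion in $\Lambda'/(F-1)\Lambda'$, and $cy=(F-1)z$ for some $z\in\Lambda'$. The class $c\eta-z$ is then $F$-invariant, hence orthogonal to $\gamma$. This gives $c=z.\gamma\in r\Z_\ell$, so $r$ divides $c$.

\medskip

In both cases $r$ is bounded, which is the desired contradiction. Hence $T^F=0$.
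\end{proof}

\begin{thebibliography}{LMS14}

\bibitem[ASD73]{ASD73} M. Artin and H. P. F. Swinnerton-Dyer, \emph{The Shafarevich--Tate conjecture for pencils of elliptic curves on $K3$ surfaces}, Invent. Math. 20 (1973).

\bibitem[Cha13]{Cha13} F. Charles, \emph{The Tate conjecture for $K3$ surfaces over finite fields}, Invent. Math. 194 (2013).

\bibitem[Cha16]{Cha16} F. Charles, \emph{Birational boundedness for holomorphic symplectic varieties, Zarhin's trick for $K3$ surfaces, and the Tate conjecture}, Ann. of Math. 184 (2016); arXiv:1407.0592.

\bibitem[CTS21]{CTS21} J.-L. Colliot-Th\'el\`ene and A. N. Skorobogatov, \emph{The Brauer--Grothendieck group}, Springer, 2021.

\bibitem[Del81]{Del81} P. Deligne, \emph{Rel\`evement des surfaces $K3$ en caract\'eristique nulle}, in Surfaces alg\'ebriques, Lecture Notes in Math. 868, Springer, 1981.

\bibitem[EGL01]{EGL01} G. Ellingsrud, L. G\"ottsche and M. Lehn, \emph{On the cobordism class of the Hilbert scheme of a surface}, J. Algebraic Geom. 10 (2001).

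\bibitem[GHJ03]{GHJ03} M. Gross, D. Huybrechts and D. Joyce, \emph{Calabi--Yau manifolds and related geometries}, Springer, 2003.

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[HS05]{HS05} N. Hoffmann and U. Stuhler, \emph{Moduli schemes of generically simple Azumaya modules}, Doc. Math. 10 (2005); arXiv:math/0411094.

\bibitem[IIK21]{IIK21} K. Ito, T. Ito and T. Koshikawa, \emph{CM liftings of $K3$ surfaces over finite fields and their applications to the Tate conjecture}, Forum Math. Sigma 9 (2021).

\bibitem[KM16]{KM16} W. Kim and K. Madapusi Pera, \emph{$2$-adic integral canonical models}, Forum Math. Sigma 4 (2016).

\bibitem[Lan14]{Lan14} A. Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. 19 (2014); arXiv:1311.2794.

\bibitem[Lie07]{Lie07} M. Lieblich, \emph{Moduli of twisted sheaves}, Duke Math. J. 138 (2007).

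\bibitem[LM75]{LM75} D. Lieberman and D. Mumford, \emph{Matsusaka's big theorem}, in Algebraic geometry (Arcata, 1974), Proc. Sympos. Pure Math. 29, Amer. Math. Soc., 1975.

\bibitem[LMS14]{LMS14} M. Lieblich, D. Maulik and A. Snowden, \emph{Finiteness of $K3$ surfaces and the Tate conjecture}, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014).

\bibitem[Mat72]{Mat72} T. Matsusaka, \emph{Polarized varieties with a given Hilbert polynomial}, Amer. J. Math. 94 (1972).

\bibitem[Mau14]{Mau14} D. Maulik, \emph{Supersingular $K3$ surfaces for large primes}, Duke Math. J. 163 (2014).

\bibitem[MP15]{MP15} K. Madapusi Pera, \emph{The Tate conjecture for $K3$ surfaces in odd characteristic}, Invent. Math. 201 (2015).

\bibitem[NO85]{NO85} N. Nygaard and A. Ogus, \emph{Tate's conjecture for $K3$ surfaces of finite height}, Ann. of Math. 122 (1985).

\bibitem[Sim94]{Sim94} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I}, Publ. Math. IH\'ES 79 (1994).

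\bibitem[Tat66a]{Tat66a} J. Tate, \emph{Endomorphisms of abelian varieties over finite fields}, Invent. Math. 2 (1966).

\bibitem[Tat66b]{Tat66b} J. Tate, \emph{On the conjectures of Birch and Swinnerton-Dyer and a geometric analog}, S\'eminaire Bourbaki, expos\'e 306, 1966.

\bibitem[Yos06]{Yos06} K. Yoshioka, \emph{Moduli spaces of twisted sheaves on a projective variety}, in Moduli spaces and arithmetic geometry, Adv. Stud. Pure Math. 45, Math. Soc. Japan, 2006; arXiv:math/0411538.

\end{thebibliography}

\end{document}
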